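\documentclass[a4paper,notitlepage]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Small R\'enyi entropy and square moduli\\
for eigenfunctions of quantized cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how close an eigenfunction of a quantized cat map can come to the
lower bound $\frac12\log N$ given by the entropic uncertainty principle. Write
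the inverse of Planck's constant as $N=q^2N_0$ with $N_0$ square free. For every
$0<\alpha<1$, the smallest R\'enyi entropy of order $\alpha$ of an eigenfunction
exceeds $\frac12\log N$ by an amount comparable to $\log N_0$, up to a bounded
error. Nothing is assumed about $N$, about the period of the map modulo $N$, or
about Hecke symmetry. In particular, for square free $N$ and $p<2$, the $L^p$
norm of every eigenfunction beats the uncertainty bound by a power of $N$. We
also show that an eigenfunction of nearly minimal entropy is close to a sum of
few Dirac combs. The proofs rest on a polynomial Freiman--Ruzsa theorem for
distributions which are almost invariant under a hyperbolic automorphism of a
finite abelian group.
\end{abstract}

\section{{\large Introduction}}

A hyperbolic matrix $A\in SL(2,\Z)$ defines a chaotic map of the torus. Its
quantization, which goes back to Hannay and Berry \cite{HB}, is a unitary
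operator $U_N(A)$ on $L^2(\Z_N)$, and one wants to know how thinly the mass of an
eigenfunction must be spread over the $N$ points of $\Z_N$. For the Hecke
eigenfunctions of Kurlberg and Rudnick \cite{KR1} the answer depends on the
arithmetic of $N$. They are uniformly bounded when $N$ is a large prime
\cite{KR2,Ku}. When $N$ is an odd square, Olofsson \cite{Ol} found one which lives
on only $\sqrt N$ points, and he studied prime powers in detail in
\cite{Ol,Ol2}. Following Anantharaman and Nonnenmacher \cite{AN}, he also deduced
from the uncertainty principle of Maassen and Uffink \cite{MU} that every
eigenfunction has Shannon entropy at least $\frac12\log N$, provided that the
lower left entry of $A$ is prime to $N$. His example attains this bound. It is
natural to ask whether square factors of $N$ are the only reason why the bound
cannot be improved.

For Hecke eigenfunctions such questions can be attacked with exponential sums.
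General eigenfunctions are harder. The period of $U_N(A)$ can be as short as
$O(\log N)$ \cite{BD}, and then the eigenspaces are huge. They contain scarred
states \cite{FND} and states with supremum norm $\gg\sqrt{N/\log N}$ \cite{KK}.
The arithmetic methods which treat whole eigenspaces \cite{KR3,Bo} need a period
which is at least a power of $N$. Nor does primality by itself improve the
uncertainty principle. Ambainis \cite{Am} showed that in prime dimension $N$
there are $N^\epsilon$ mutually unbiased bases in which one state has average
entropy at most $(\frac12+\frac\epsilon2+o(1))\log N$. We know of no earlier power
improvement of the uncertainty bound which holds for all eigenfunctions, even for
prime $N$.

We answer the question for all R\'enyi entropies $h_\alpha$ of order
$0<\alpha<1$. Write $N=q^2N_0$ with $N_0$ square free. Theorem~\ref{main} says that
there are positive constants $\delta$ and $C$, depending only on $A$ and $\alpha$,
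such that for every $N$
$$\frac12\log N+\delta\log N_0-C\ \le\ \min_\psi h_\alpha(\psi)\ \le\
\frac12\log N+\frac12\log N_0+\log 2,$$
where $\psi$ runs through all normalized eigenfunctions. The upper bound is
Olofsson's example, and the lower bound is new. For $\alpha=\frac12$ it takes the
form
$$\|\psi\|_1\gg N^{-1/4}N_0^{\delta'}\|\psi\|_2,\qquad \delta'>0 .$$
The bound comes from a description of the states of small entropy
(Theorem~\ref{inverse}). Suppose that a state, which need not be an
eigenfunction, has entropy at most $\frac12\log N+\log K$ at all times. Then
$N_0\le(2K)^C$, and the state is within $\varepsilon$ of a linear combination of
$(K/\varepsilon)^C$ Dirac combs with $q$ teeth. Any combination of $J$ such combs
has entropy at most $\frac12\log N+\log J$, so the polynomial dependence on $K$ is
the right one.

For $\alpha>1$ even the bound $\frac12\log N$ is false. We do not settle the
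remaining case $\alpha=1$, the Shannon entropy, since our $\delta$ degenerates as
$\alpha\to1$. The constant $\delta$ is effective but very small, and we do not
compute it.

The proof has three parts. A state of small entropy is almost fixed by about $N$
translations of phase space, and these form a set with many small projections
(Section~\ref{sec-ent}). Such a set contains an approximate group which is almost
invariant under all powers of $A^2$ (Section~\ref{sec-proj}). Finally, an
approximate group of this kind is close to a true subgroup, with polynomial
losses (Section~\ref{sec-pfr}). The powers of $A$ may give only $O(\log N)$
different maps, which is too few for the usual sum-product arguments \cite{BKT}
to gain a power of $N$.

The last part uses the entropy method by which Gowers, Green, Manners and Tao
proved Marton's conjecture in groups of bounded torsion \cite{G1,G2}. From them we
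take the minimization with a penalty, the comparison of sums with fibres, and the
approximate independence of row sums and column sums. Their final step uses the
torsion. We replace it by an argument based on the fact that an integer $n$ is a
sum of $O(\log n)$ signed powers of a hyperbolic automorphism. Digit expansions
were used for sums of dilates by Bukh \cite{Bu}, and Lemma~\ref{sym} is an
entropy version of the theorem of Schlichting, Bergman and Lenstra \cite{Sch,BL}.
The passage from a state to an approximate group of translations is in the spirit
of recent work on testing stabilizer states \cite{AD,BDH}.

\section{{\large Short description of the model}}

Throughout the paper $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\in SL(2,\Z)$ is fixed, and $t=a+d$ satisfies $|t|>2$. In particular $c\neq0$. The
matrix acts on row vectors $z=(y,\xi)\in\Z_N^2$. We put $e(x)=e^{2\pi ix}$ and
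$\|\psi\|_p^p=\frac1N\sum_x|\psi(x)|^p$, and we call $\psi$ normalized if
$\|\psi\|_2=1$. The translations of phase space act on $L^2(\Z_N)$ by
$$T(z)\psi(x)=e\left(\frac{\xi x}{N}\right)\psi(x+y).$$
They satisfy $T(z)T(z')=e(\langle z,z'\rangle/N)T(z')T(z)$, where
$\langle z,z'\rangle=y\xi'-y'\xi$. All that we use about the unitary operator
$U=U_N(A)$ is Egorov's property (see \cite{KR1}):
\begin{equation}\label{egorov}
U^{-1}T(z)U\ \text{ is a scalar multiple of }\ T(zA).
\end{equation}

\begin{define}
Let $\psi$ be normalized and put $\mu(x)=|\psi(x)|^2/N$. For $\alpha>0$,
$\alpha\ne1$, the R\'enyi entropy of $\psi$ is
$$h_\alpha(\psi)=\frac1{1-\alpha}\log\sum_{x\in\Z_N}\mu(x)^\alpha .$$
\end{define}

The entropy decreases with $\alpha$ and tends to the Shannon entropy as
$\alpha\to1$. It never exceeds the logarithm of the size of the support. For
$p=2\alpha$ we have
\begin{equation}\label{lp}
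\log\|\psi\|_p=\left(\frac1p-\frac12\right)\left(h_\alpha(\psi)-\log N\right).
\end{equation}

\begin{define}
Write $N=q^2N_0$ with $N_0$ square free. For $0\le x<N/q$ and $l\in\Z_q$, the comb
$\zeta_{x,l}$ is the function which equals $e(lj/q)$ at $x+jN/q$, for $j\in\Z_q$,
and vanishes elsewhere.
\end{define}

The $N$ combs form an orthogonal basis. Let $V_0=(N/q)\Z_N$ be the subgroup of
order $q$. Then $z\mapsto T(z)$ is a representation of $V_0\times V_0$. Each
character occurs on a space spanned by $N_0$ combs, namely those with given $l$
and given $x$ modulo $q$.

\begin{remark*}
For the standard quantization, under the usual congruence conditions on $A$, the
invariant subspaces of \cite[Section 4]{Ol} contain an eigenfunction supported on
at most $2N/q=2\sqrt{NN_0}$ points.
\end{remark*}

\section{{\large Almost invariant distributions}}\label{sec-pfr}

In this section $G$ is a finite abelian group, $\varphi$ is an automorphism of
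$G$, and $\Gamma=\{\pm\varphi^j;\ j\in\Z\}$. We assume that $f(\varphi)=0$ for a
polynomial $f\in\Z[x]$ with no zeros on the unit circle. Implied constants depend
only on $f$, unless something else is indicated. The symbol $\E_\gamma$ denotes
the average over $\Gamma$.

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. If $X$ and
$Y$ are independent with distributions $\mu$ and $\nu$, their Ruzsa distance is
$$\dd[\mu;\nu]=\dd[X;Y]=\Ent(X-Y)-\tfrac12\Ent(X)-\tfrac12\Ent(Y).$$
We use the following facts, which can be found in \cite{Tao} and
\cite[Appendix A]{G1}. The distance is symmetric, satisfies the triangle
inequality, and is at least $\frac12|\Ent(X)-\Ent(Y)|$. If $\dd[X;-X]=0$, then $X$
is uniform on a coset of a subgroup. For independent $X,Y,Z$,
\begin{equation}\label{KV}
\Ent(X+Y+Z)-\Ent(Y+Z)\le\Ent(X+Z)-\Ent(Z).
\end{equation}
Finally, let $X,Y$ be arbitrary, let $Z=X+Y$, and let $X_1,X_2$ be conditionally
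independent copies of $X$ given $Z$. The entropic Balog--Szemer\'edi--Gowers lemma
says that
\begin{equation}\label{BSG}
\Ent(X_1+X_2\,|\,Z)-\Ent(X\,|\,Z)\le3\,\Inf(X;Y)+2\Ent(Z)-\Ent(X)-\Ent(Y).
\end{equation}

\begin{lemma}\label{digits}
Multiplication by an integer $n\ge0$ on $G$ is a sum of $O(\log(n+2))$ elements of
$\Gamma$.
\end{lemma}

\begin{proof}
On the unit circle $1/f(x)=w(x)=\sum_{i\in\Z}w_ix^i$, where the $w_i$ are real and
decay exponentially. Let $g$ be the Laurent polynomial obtained by rounding each
coefficient of $nw$ to a nearest integer. The coefficients of $nw-g$ have absolute
sum $O(\log(n+2))$. Hence so do those of $n-fg=f\cdot(nw-g)$, which is a Laurent
polynomial over $\Z$. Now put $x=\varphi$.
\end{proof}

\begin{lemma}\label{sym}
Let $\mu$ be a distribution on $G$ and let $\rho>0$. Assume that
$\Ent(\mu*\mu)-\Ent(\mu)\le s$ and that $\dd[\mu;\gamma\mu]\le\rho$ for all
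$\gamma\in\Gamma$. Then there is a distribution $\nu$ such that
$\E_\gamma\dd[\nu;\gamma\mu]\le2\rho$ and $\dd[\nu;\gamma\nu]=O(\sqrt{\rho s})$ for
all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Put $F(\nu)=\E_\gamma\dd[\nu;\gamma\mu]$ and
$g(x)=\frac14(\rho-\sqrt{\rho^2+x^2})$. Let $\nu$ minimize
$$\Phi(\nu)=F(\nu)+g(\Ent(\nu)-\Ent(\mu)),$$
and put $x=\Ent(\nu)-\Ent(\mu)$. Since $g(x)\ge-|x|/4\ge-F(\nu)/2$ and
$\Phi(\mu)\le\rho$, we have $F(\nu)\le2\rho$ and $|x|\le4\rho$. Fix $\gamma$ and put
$r=\dd[\nu;\gamma\nu]$, so that $r\le2F(\nu)\le4\rho$.

Let $X_1,X_2$ be independent with distributions $\nu$ and $-\gamma\nu$. Both
minimize $\Phi$, because $F$ is $\Gamma$-invariant. Let $\nu_+$ be the distribution
of $X_1+X_2$, and let $\nu_-$ be the conditional distribution of $X_1$ given
$X_1+X_2$. Then $\Ent(\nu_+)=\Ent(\nu)+r$ and $\E\,\Ent(\nu_-)=\Ent(\nu)-r$. If
$Z_1,Z_2$ are further independent variables, both with distribution $\gamma'\mu$,
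then
\begin{align*}
&\Ent(X_1+Z_1)+\Ent(X_2+Z_2)\\
&\qquad\ge\Ent(X_1+X_2+Z_1+Z_2)+\Ent(X_1+Z_1\,|\,X_1+X_2,\,Z_1+Z_2)\\
&\qquad\ge\Ent(X_1+X_2+Z_1)+\Ent(X_1+Z_1\,|\,X_1+X_2)-\Inf(Z_1;Z_1+Z_2),
\end{align*}
and the last mutual information is at most $s$. Averaging over $\gamma'\in\Gamma$
gives $F(\nu_+)+\E F(\nu_-)\le2F(\nu)+s$. By minimality and the concavity of $g$,
$$2\Phi(\nu)\le\Phi(\nu_+)+\E\,\Phi(\nu_-)\le2F(\nu)+s+g(x+r)+g(x-r).$$
Thus $2g(x)-g(x+r)-g(x-r)\le s$. Since $-g''\gg1/\rho$ on $[-8\rho,8\rho]$, we get
$r^2\ll\rho s$.
\end{proof}

Conditioning destroys the invariance of a single distribution. We therefore work
with random distributions.

\begin{define}
An ensemble $\cX$ is a $\Gamma$-invariant Borel probability measure on the simplex
of distributions on $G$. A sample of $\cX$ is obtained by drawing a distribution
from $\cX$, called the label, and then a point of $G$ from the label. We write
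$\Ent(\cX)$ for the mean entropy of the label and $\dd[\cX;\cY]$ for the mean
distance between independent labels, and we put $\sigma(\cX)=\dd[\cX;\cX]$.
\end{define}

Entropies involving samples are always conditioned on all the labels. The triangle
inequality extends by averaging, also when one of the arguments is a single
distribution. Since $-1\in\Gamma$, a distance to an ensemble can be computed with
a sum in place of the difference.

Let $Y_1,Y_2,\dots$ be independent samples of $\cY$. We denote by $\cY^{*n}$ the
ensemble given by the conditional distribution of $Y_1+\dots+Y_n$ given the
labels. We denote by $\cY^\flat$ the ensemble given by the conditional
distribution of $Y_1$ given $Y_1+Y_2$ and the labels.

\begin{lemma}\label{ops}
We have $\Ent(\cY^{*2})=\Ent(\cY)+\sigma(\cY)$ and
$\Ent(\cY^\flat)=\Ent(\cY)-\sigma(\cY)$. Moreover
$$\dd[\cY^{*n};\cY]\le n\sigma(\cY),\qquad \dd[\cY^\flat;\cY]\le2\sigma(\cY),\qquad
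\sigma(\cY^{*2})+\sigma(\cY^\flat)\le2\sigma(\cY).$$
\end{lemma}

\begin{proof}
The two identities follow from the definitions and the chain rule. The first
inequality follows from (\ref{KV}), and the second from
$\Ent(Y_1+Y_3\,|\,Y_1+Y_2)\le\Ent(Y_1+Y_3)$. For the third, insert the identities
into
$$\Ent(Y_1+Y_3)+\Ent(Y_2+Y_4)\ge\Ent(Y_1+\dots+Y_4)
+\Ent(Y_1+Y_3\,|\,Y_1+Y_2,\,Y_3+Y_4).\qedhere$$
\end{proof}

\begin{thm}\label{pfr}
Let $X$ be a random element of $G$ with $\dd[X;\gamma X]\le D$ for all
$\gamma\in\Gamma$. Then there is a $\varphi$-invariant subgroup of $G$ whose uniform
distribution has distance $O(D)$ from $X$.
\end{thm}

\begin{proof}
Let $k$ be a large even integer depending on $f$, and let $\eta>0$ be small in
terms of $k$ and $f$. Let $\cX_0$ be the ensemble which is uniform on the
distributions of the $\gamma X$. By compactness some ensemble $\cX$ minimizes
$\sigma(\cX)+\eta\,\dd[\cX;\cX_0]$. Put $\sigma=\sigma(\cX)$. Comparison with $\cX_0$
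gives $\dd[\cX;\cX_0]\le(1+1/\eta)D$, and every ensemble $\cY$ satisfies
\begin{equation}\label{min}
\sigma(\cY)\ge\sigma-\eta\,\dd[\cY;\cX].
\end{equation}

Suppose that $\sigma=0$. Then any two distributions in the support of $\cX$ have
distance zero. The support is $\Gamma$-invariant, so they are all uniform on
cosets of one $\Gamma$-invariant subgroup. The uniform distribution on this
subgroup has distance $\dd[\cX;\cX_0]=O(D)$ from $X$, as required. We now assume
that $\sigma>0$ and derive a contradiction.

Put $m=2^k$. By Lemma~\ref{digits} there is a power of two $\ell=O(k)$ such that
every integer in $[0,m]$ acts on $G$ as a sum of at most $\ell$ elements of
$\Gamma$. Put $M=m\ell^2$, so that $M\le m^3$, and write $H_n=\Ent(\cX^{*n})$.

By Lemma~\ref{ops} and the triangle inequality, an ensemble obtained from $\cX$ by
$O_k(1)$ applications of $\cY\mapsto\cY^{*2}$ and $\cY\mapsto\cY^\flat$ has distance
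$O_k(\sigma)$ from $\cX$. By (\ref{min}) it satisfies
$\sigma(\cY)\ge\sigma-O_k(\eta\sigma)$. The last inequality of Lemma~\ref{ops} then
gives $\sigma(\cX^{*2^j})=\sigma+O_k(\eta\sigma)$ for $j\le3k$, by induction on $j$.
For small $\eta$ we conclude that
\begin{equation}\label{growth}
|H_{2^j}-H_1-j\sigma|\le\frac\sigma m\quad(j\le3k),\qquad
\Ent\left((\cX^\flat)^{*m}\right)\ge H_1+(k-1)\sigma-\frac\sigma m .
\end{equation}
In particular $H_M-H_m=O(\sigma\log k)$.

Let $X_j,Y_j$, $j\ge0$, be independent samples of $\cX$, and let $S$ be an
independent sample of $\cX^{*M}$. Put $Z_j=X_j+Y_j$ and
$$C=\sum_{j<m}jZ_j,\qquad T=\sum_{j<m}Z_j,\qquad R=\sum_{j<m}Y_j .$$

\medskip\noindent\emph{Step 1: the weights in $C$ cost little entropy.}
Put $n=m\ell$ and write $S=S_1+\dots+S_\ell$ with independent samples $S_i$ of
$\cX^{*n}$. By (\ref{KV}) the increments of $H_n$ are nonincreasing, so
$H_{n+1}-H_n\le2(H_n-H_{n/2})/n\le4\sigma/n$. For $j<m$ write
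$j=\gamma_1+\dots+\gamma_r$ on $G$, with $r\le\ell$. The variables
$\gamma_iX_j+S_i$ are independent given $X_j$, and each $\gamma_iX_j$ is a sample
of $\cX$. Hence
$$\Ent(jX_j+S)-\Ent(S)=\Inf(X_j;jX_j+S)\le\sum_{i\le r}\Inf(X_j;\gamma_iX_j+S_i)
\le\frac{4\ell\sigma}n=\frac{4\sigma}m .$$
The same holds for $Y_j$. Adding the $2m$ terms by means of (\ref{KV}), we obtain
\begin{equation}\label{CS}
\Ent(C+S)\le H_M+8\sigma .
\end{equation}
This is the only step in which the hypothesis on $\varphi$ is used.

\medskip\noindent\emph{Step 2: given $T$, the variable $R$ is almost independent of
$C$.} We have
\begin{equation}\label{RT}
\Ent(R\,|\,T)=2H_m-H_{2m},\qquad
\Ent(R\,|\,Z_0,\dots,Z_{m-1})=\Ent\left((\cX^\flat)^{*m}\right).
\end{equation}
Both $C$ and $T$ are functions of the $Z_j$. Therefore (\ref{growth}) gives
$\Inf(R;C\,|\,T)\le4\sigma/m$.

\medskip\noindent\emph{Step 3: given $T$, adding $R$ hardly increases the entropy of
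$C$.} Let $\Theta(n)$ be the entropy of $\sum_{j<n}(jZ_j,Z_j)\in G^2$. The
automorphism $(x,y)\mapsto(x+y,y)$ of $G^2$ raises all the weights $j$ by one. It
therefore follows from (\ref{KV}) that
$\Theta(n+1)-\Theta(n)\le\Theta(n)-\Theta(n-1)$. Moreover $\Theta(2)=2H_2\ge2H_1$,
while $\Theta(m)\le\Ent(C)+\Ent(T)\le2H_1+O(k\sigma)$ by (\ref{growth}) and
(\ref{CS}). Thus $\Theta(m+1)-\Theta(m)=O(k\sigma/m)$. Now
$$(C+R,T)=\sum_{j<m}(jX_j,X_j)+\sum_{j<m}((j+1)Y_j,Y_j).$$
After renumbering the $Y_j$ this is a part of the sum which defines $\Theta(m+1)$,
so $\Ent(C+R,T)\le\Theta(m+1)$. Since $\Ent(C,T)=\Theta(m)$, we have shown that
\begin{equation}\label{kappa}
\Inf(R;C\,|\,T)\le\kappa,\qquad \Ent(C+R\,|\,T)\le\Ent(C\,|\,T)+\kappa
\end{equation}
for some $\kappa=O(k\sigma/m)$.

\medskip\noindent\emph{Step 4: a random walk of slow growth.}
From now on everything is conditioned on $T$ as well as on the labels. By
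(\ref{kappa}) we have $\Inf(R;C+R)\le2\kappa$. We define a Markov chain, independent
of $S$. Let $C_0$ be distributed as $C$. Given $C_i$, draw $R_i$ from the
distribution of $R$ given $C=C_i$. Next draw $R_i'$ from the distribution of $R$
given $C+R=C_i+R_i$. Put $\Delta_i=R_i-R_i'$ and $C_{i+1}=C_i+\Delta_i$. Both
$(C_i,R_i)$ and $(C_{i+1},R_i')$ are distributed as $(C,R)$, so the chain is
stationary. Since $\Inf(C_i,R_i;R_i')=\Inf(C+R;R)\le2\kappa$, we have
$$\Inf(C_i;\Delta_i)\le3\kappa,\qquad
\Ent(\Delta_i)\ge\Ent(R_i\,|\,R_i')\ge\Ent(R)-2\kappa .$$
By the Markov property,
$$\Ent(C_0,\Delta_0,\dots,\Delta_{n-1})\ge\Ent(C_0)+\sum_{i<n}\Ent(\Delta_i)-3n\kappa .$$
Hence two disjoint subfamilies of $C_0,\Delta_0,\dots,\Delta_{n-1}$ have mutual
information at most $3n\kappa$.

Put $D_n=C_n-C_0=\Delta_0+\dots+\Delta_{n-1}$. For $1\le n\le\sqrt m$ and large $k$
we have $n\kappa\le\sigma/k$. Using (\ref{growth}), (\ref{CS}) and (\ref{RT}) we
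get
\begin{align}
\Ent(D_n)&\ge\Ent(\Delta_0\,|\,\Delta_1,\dots,\Delta_{n-1})\ge H_m-2\sigma,\label{low}\\
\Ent(D_n)&\le\Ent(D_n+S)\le\Ent(C_n+S)+\Inf(C_0;D_n)\le H_M+9\sigma.\label{up}
\end{align}
These bounds differ by $O(\sigma\log k)$, and there are $k/2$ doublings between $1$
and $\sqrt m$. So some $n\le\sqrt m/2$ satisfies
$$\Ent(D_{2n})-\Ent(D_n)\le O\left(\frac{\sigma\log k}k\right).$$

\medskip\noindent\emph{Step 5: the contradiction.}
The variables $D_n$ and $D_{2n}-D_n$ have the same distribution, and their mutual
information is at most $6\sigma/k$. Let $\mu$ be the conditional distribution of
$D_n$ given $D_{2n}$, $T$ and the labels. By (\ref{BSG}),
$$\E\left(\Ent(\mu*\mu)-\Ent(\mu)\right)=O\left(\frac{\sigma\log k}k\right).$$
By (\ref{low}) we also have
$\E\,\Ent(\mu)\ge2\Ent(D_n)-\Ent(D_{2n})-6\sigma/k\ge H_m-O(\sigma)$. Together with
(\ref{up}) this gives
$$\E\,\dd[\mu;\cX^{*M}]\le\Ent(D_n+S)-\tfrac12\E\,\Ent(\mu)-\tfrac12H_M
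=O(\sigma\log k).$$
Both random quantities are nonnegative. By Markov's inequality we can fix one $\mu$
which satisfies both bounds without the expectations. Since $\cX^{*M}$ is
invariant, $\dd[\mu;\gamma\mu]\le2\,\dd[\mu;\cX^{*M}]=O(\sigma\log k)$ for all $\gamma$.

Let $\nu$ be given by Lemma~\ref{sym}, and let $\cY$ be the ensemble which is
uniform on the $\gamma\nu$. Then
$$\sigma(\cY)=O\left(\frac{\sigma\log k}{\sqrt k}\right),\qquad
\dd[\cY;\cX]\le\dd[\cY;\mu]+\dd[\mu;\cX^{*M}]+\dd[\cX^{*M};\cX]=O_k(\sigma).$$
Choose $k$ so large that $\sigma(\cY)\le\sigma/2$. For small $\eta$ this
contradicts (\ref{min}).
\end{proof}

\begin{remark*}
If $f$ is a nonzero constant and $\varphi$ is the identity, Theorem~\ref{pfr} is
the entropy form of Marton's conjecture in bounded torsion \cite{G2}, without
explicit constants. Some hypothesis on $\varphi$ is needed, as an interval in a
large cyclic group shows. Intervals also show that it is not enough to use
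boundedly many powers of $\varphi$.
\end{remark*}

\section{{\large Sets with small projections}}\label{sec-proj}

Let $\pi_k(z)$ be the first coordinate of $zA^k$. Then $\pi_2=t\pi_1-\pi_0$, and the
map $z\mapsto(\pi_0z,\pi_1z)=(y,ay+c\xi)$ is at most $|c|$-to-one. Given a parameter
$Q\ge2$, we write $X\lesssim Y$ if $X\le Q^CY$ for a constant $C$ depending only on
$A$. In particular $C$ does not depend on $k$ or $N$. For a set $Y$ we write $nY$
for the $n$-fold sumset and $n\cdot Y$ for the dilate.

We use three standard results, see \cite{TV}. The Balog--Szemer\'edi--Gowers
theorem says that if $|P|\le M$ and $x_1-x_2=x_3-x_4$ has $\gtrsim M^3$ solutions in
$P$, then some $P'\subseteq P$ satisfies $|P'|\gtrsim M$ and $|P'-P'|\lesssim M$. The
Pl\"unnecke--Ruzsa inequality says that $|L-L|\le K|L|$ implies
$|iL-jL|\le K^{i+j}|L|$. Ruzsa's covering lemma says that if $|X+Y|\le K|Y|$, then
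$X$ is covered by at most $K$ translates of $Y-Y$.

\begin{thm}\label{proj}
Let $M\ge1$ and $L\subseteq\Z_N^2$. Assume that $|\pi_kL|\le M$ for all $k\in\Z$ and
that $|L|\ge M^2/Q$. Then there is a subgroup $V\subseteq\Z_N$ with $|V|\lesssim M$
such that some coset of $V\times V$ contains $\gtrsim M^2$ points of $L$.
\end{thm}

\begin{proof}
We first pass to a subset with small doubling. After discarding at most half of
$L$ we may assume that every nonempty fibre of $\pi_0$ in $L$ has $\gtrsim M$ points.
There are $\gtrsim M^2$ pairs $(x,y)\in\pi_0L\times\pi_1L$ with $ty-x\in\pi_2L$. By
Cauchy--Schwarz, the equation $x-x'=t(y-y')$ has $\gtrsim M^3$ solutions with
$x,x'\in\pi_0L$ and $y,y'\in\pi_1L$. The equation $t(y_1-y_2)=t(y_3-y_4)$ has at most
$|t|M^3$ solutions in $\pi_1L$. Another use of Cauchy--Schwarz therefore gives
$\gtrsim M^3$ solutions of $x_1-x_2=x_3-x_4$ in $\pi_0L$. Take $P'\subseteq\pi_0L$ as in
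the Balog--Szemer\'edi--Gowers theorem and replace $L$ by $L\cap\pi_0^{-1}P'$. The
same argument applied to $LA$ treats $\pi_1$. We may thus assume that
$$|L|\gtrsim M^2,\qquad |L-L|\le|c|\,|\pi_0L-\pi_0L|\,|\pi_1L-\pi_1L|\lesssim M^2 .$$

Put $Y=L-L$. For bounded $n$ we have $|nY+L|\lesssim|L|$, so $nY$ is covered by
$\lesssim1$ translates of $Y$. Call an integer matrix $B$ good if $YB$ is covered by
$\lesssim1$ translates of $Y$. The difference and the product of two good matrices
are good, with a larger exponent. We shall show that $c^2A^{2k}$ is good,
uniformly in $k$.

The kernel of $\pi_k$ consists of the multiples of $e_k=(0,1)A^{-k}$. Put
$B_k=\{x\in\Z_N;\ xe_k\in Y\}$. Some fibre of $\pi_k$ in $L$ has at least $|L|/M$
points. This gives both $|B_k|\gtrsim M$ and
$$|\pi_k(2Y)|\le\frac M{|L|}\,|2Y+L|\lesssim M .$$
Since $\pi_k(e_{k-1})=c$, we have $c\cdot B_{k-1}\subseteq\pi_kY$, and hence
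$|\pi_kY+c\cdot B_{k-1}|\lesssim|c\cdot B_{k-1}|$. Thus $\pi_kY$ is covered by
$\lesssim1$ translates of $c\cdot(B_{k-1}-B_{k-1})$. Multiplying by $e_{k-1}$, we see
that the image of $Y$ under $z\mapsto\pi_k(z)e_{k-1}$ is covered by $\lesssim1$
translates of $2|c|Y$. The matrix of this map is $E_k=A^kEA^{1-k}$, where
$E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. So $E_k$ is good.

Now put $J=AE-EA=\left(\begin{smallmatrix}-c&a-d\\0&c\end{smallmatrix}\right)$. Then
$J^2=c^2I$, and $A^2=tA-I$ gives $AJ=JA^{-1}$. Since $E_{k+1}-E_k=A^kJA^{-k}$, we
find that
$$(E_{k+1}-E_k)(E_1-E_0)=A^kJA^{-k}J=c^2A^{2k}$$
is good. Multiplication by $c^2$ on $\Z_N^2$ is at most $c^4$-to-one, so
$|Y+YA^{2k}|\lesssim M^2$ for every $k$.

Let $X$ be uniform on $L$. We have shown that $\dd[X;\pm XA^{2k}]=O(\log Q)$ for all
$k$. The polynomial $x^2-(t^2-2)x+1$ annihilates $A^2$ and has no zeros on the unit
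circle. Theorem~\ref{pfr} therefore gives an $A^2$-invariant subgroup
$G_0\subseteq\Z_N^2$ whose uniform distribution has distance $O(\log Q)$ from $X$.
Consequently $|G_0|\lesssim M^2$, and the image of $X$ in $\Z_N^2/G_0$ has entropy
$O(\log Q)$. So some coset of $G_0$ contains $\gtrsim M^2$ points of $L$.

Of these points, $\gtrsim M$ lie in one fibre of $\pi_0$. Hence
$|G_0\cap\ker\pi_0|\gtrsim M$, and $V=\pi_0G_0$ has $\lesssim M$ elements. The lower
left entry of $A^2$ is $ct$, so by invariance every $(y,\xi)\in G_0$ satisfies
$y\in V$ and $ct\xi\in V$. It follows that $G_0$ is covered by at most $|ct|$ cosets
of $V\times V$, and the theorem follows.
\end{proof}

\section{{\large R\'enyi entropies of eigenfunctions}}\label{sec-ent}

We fix $0<\alpha<1$, and from now on the exponents hidden in $\lesssim$ may also
depend on $\alpha$. It is convenient to use the counting measure on $\Z_N$. We
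write $\|v\|$ for the corresponding $\ell^2$ norm. For a normalized $\psi$ we put
$u=\psi/\sqrt N$, so that $\|u\|=1$ and $\mu=|u|^2$.

\begin{define}
For $v:\Z_N\to\mathbb C$ and $z\in\Z_N^2$ we let
$W_v(z)=\sum_x\left(T(z)v\right)(x)\overline{v(x)}$.
\end{define}

Parseval's identity gives
\begin{equation}\label{pars}
\sum_\xi|W_v(y,\xi)|^2=N\sum_x|v(x)|^2|v(x+y)|^2 .
\end{equation}
The same identity for two different functions shows that, for $\|v\|,\|w\|\le1$,
\begin{equation}\label{stab}
|W_v(z)-W_w(z)|\le2\|v-w\|,\qquad \sum_z|W_v(z)-W_w(z)|^2\le4N\|v-w\|^2 .
\end{equation}

\begin{lemma}\label{sparse}
Assume that $\|v\|\le1$ and that $U^{-k}v$ is supported on at most $M$ points. Then
there is a function $r\ge0$ on $\Z_N$ with $\sum_yr(y)\le M$ and
$|W_v(z)|\le r(\pi_kz)$ for all $z$. If $k=1$, then for all $x$ and $y$
$$\sum_\xi|W_v(y,\xi)|\le|c|M,\qquad |v(x)|^2\le\frac{|c|M}N .$$
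\end{lemma}

\begin{proof}
Put $w=U^{-k}v$ and $r(y)=\sum_x|w(x)w(x+y)|$. By (\ref{egorov}) we have
$|W_v(z)|=|W_w(zA^k)|\le r(\pi_kz)$, and $\sum_yr(y)=(\sum_x|w(x)|)^2\le M$. For
$k=1$ the map $\xi\mapsto\pi_1(y,\xi)$ is at most $|c|$-to-one, which gives the bound
for the sum. The last bound follows since $W_v(0,\cdot)$ is the Fourier transform
of $|v|^2$.
\end{proof}

The next lemma is the point where square factors of $N$ enter.

\begin{lemma}\label{iso}
Let $V\subseteq\Z_N$ be a subgroup of order $n$ and let $\|v\|=1$. For every coset
$\mathcal C$ of $V\times V$,
$$\sum_{z\in\mathcal C}|W_v(z)|^2\le n\gcd(n,N/n).$$
\end{lemma}

\begin{proof}
Put $\mathcal T(z)=T(z)\otimes T(z)^*$ and $\mathcal S=\sum_{z\in\mathcal C}\mathcal T(z)$.
The sum in the lemma is the inner product of $\mathcal S(v\otimes v)$ with
$v\otimes v$. The commutation relation gives
$\mathcal T(z)^*\mathcal T(z+w)=e(-\langle z,w\rangle/N)\mathcal T(w)$, so
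$$\mathcal S^*\mathcal S=\sum_{w\in V\times V}\mathcal T(w)\sum_{z\in\mathcal C}
e\left(-\frac{\langle z,w\rangle}N\right).$$
The inner sum vanishes unless both coordinates of $w$ lie in the annihilator of
$V$, which is the subgroup of order $N/n$. There are $\gcd(n,N/n)^2$ such $w$, and
hence $\|\mathcal S\|^2\le n^2\gcd(n,N/n)^2$.
\end{proof}

We now consider a normalized $\psi$ and a number $K>0$ such that
\begin{equation}\label{hyp}
h_\alpha(U^k\psi)\le\frac12\log N+\log K\qquad\text{for all }k\in\Z .
\end{equation}
For $0<\eta<1$ put $M(\eta)=K\eta^{-2/(1-\alpha)}\sqrt N$. By (\ref{hyp}), the points
where $|U^{-k}u|^2<1/M(\eta)$ carry mass at most
$(K\sqrt N/M(\eta))^{1-\alpha}=\eta^2$. We remove these points from $U^{-k}u$ and
apply $U^k$. This gives a function $u_{k,\eta}$ with
\begin{equation}\label{trunc}
\|u_{k,\eta}\|\le1,\qquad\|u-u_{k,\eta}\|\le\eta,\qquad
|\operatorname{supp}U^{-k}u_{k,\eta}|\le M(\eta).
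\end{equation}

\begin{lemma}\label{key}
Assume (\ref{hyp}) with $K\ge1$. Let $0<\varepsilon\le\frac12$, put
$Q=K/\varepsilon$, and let $\Omega\subseteq\Z_N$ satisfy $\mu(\Omega)\ge\varepsilon^2$.
Then $N_0\lesssim1$, and there is a coset of $V_0$ whose intersection with $\Omega$
has mass $\gtrsim1$.
\end{lemma}

\begin{proof}
Note that $M(\eta)\lesssim\sqrt N$ whenever $\eta\gtrsim1$. We first find many popular
differences in $\Omega$. Take $\eta=\varepsilon/4$ and put $\rho=|u_{1,\eta}|^2$. By
Lemma~\ref{sparse}, its Fourier transform $\hat\rho(\xi)=\sum_x\rho(x)e(\xi x/N)$
satisfies
$$|\hat\rho|\le1,\qquad\sum_\xi|\hat\rho(\xi)|\lesssim\sqrt N,\qquad
\max\rho\lesssim N^{-1/2}.$$
Let $\Omega'$ be the set of $x\in\Omega\cap\operatorname{supp}u_{0,\eta}$ with
$\rho(x)\ge\mu(x)/4$. Where the last inequality fails we have
$|u-u_{1,\eta}|^2\ge\mu/4$. Hence $\mu(\Omega')\ge\varepsilon^2-5\eta^2\ge\varepsilon^2/2$,
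while $|\Omega'|\lesssim\sqrt N$. Let $g$ be the restriction of $\mu$ to $\Omega'$. By
Cauchy--Schwarz, $\sum g\rho\ge\frac14\sum g^2\gtrsim N^{-1/2}$. The identity of
Parseval and H\"older's inequality give
$$\sqrt N\lesssim N\sum_xg(x)\rho(x)\le\Big(\sum_\xi|\hat g|^4\Big)^{1/4}
\Big(\sum_\xi|\hat\rho|^{4/3}\Big)^{3/4}\lesssim N^{3/8}\Big(\sum_\xi|\hat g|^4\Big)^{1/4}.$$
So the function $\nu(y)=\sum_xg(x)g(x+y)$ satisfies
$\sum\nu^2=N^{-1}\sum|\hat g|^4\gtrsim N^{-1/2}$. We also have $\sum\nu\le1$ and
$\max\nu\le4\max\rho\lesssim N^{-1/2}$. Put $\beta=\frac12\sum\nu^2$ and
$B=\{y;\ \nu(y)\ge\beta\}$. Then
$$\beta\gtrsim N^{-1/2},\qquad|B|\lesssim\sqrt N,\qquad
\theta:=\sum_{y\in B}\nu(y)\ge\frac\beta{\max\nu}\gtrsim1 .$$

Next we show that $W=W_u$ is large at many points above $B$. By (\ref{pars}), the
sum of $|W|^2$ over $B\times\Z_N$ is at least $\theta N$, and the sum over $\Z_N^2$ is
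$N$. We use a second, finer approximation $w=u_{1,\theta/8}$ and put
$$\tau=\frac{\theta N}{4|c|\,|B|\,M(\theta/8)}\gtrsim1,\qquad
L=\{z\in B\times\Z_N;\ |W(z)|\ge\tau\}.$$
By Lemma~\ref{sparse}, (\ref{stab}) and Cauchy--Schwarz,
$$\sum_{z\in(B\times\Z_N)\setminus L}|W|^2\le\tau\sum_{B\times\Z_N}|W_w|
+\sum_{\Z_N^2}|W|\,|W-W_w|\le\frac{\theta N}4+\frac{\theta N}4 .$$
Since $|W|\le1$, it follows that $|L|\ge\theta N/2\gtrsim N$ and that $\tau\le1$. For
any $k$, the function $v=u_{k,\tau/4}$ satisfies $|W_v|\ge\tau/2$ on $L$, by
(\ref{stab}). Lemma~\ref{sparse} therefore gives
$$|\pi_kL|\le\frac{2M(\tau/4)}\tau\lesssim\sqrt N\qquad\text{for all }k\in\Z .$$

We can now apply Theorem~\ref{proj}, with a power of $Q$ in place of $Q$. We obtain
a subgroup $V$ of order $n\lesssim\sqrt N$ and a coset $\mathcal C$ of $V\times V$ with
$|L\cap\mathcal C|\gtrsim N$. Put $n'=\gcd(n,N/n)$. Lemma~\ref{iso} shows that
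$nn'\gtrsim N$, so $n'\gtrsim\sqrt N$. But $n'^2$ divides $N$, and hence $n'$ divides
$q$. This proves that $N_0=N/q^2\lesssim1$.

The group $V\cap V_0$ contains the subgroup of order $n'$, so it has index
$\lesssim1$ in $V$. The points of $L\cap\mathcal C$ have $\gtrsim\sqrt N$ different first
coordinates, which lie in $B$ and in one coset of $V$. Thus some coset $y_0+V_0$
contains $\gtrsim\sqrt N$ elements of $B$. Letting $P$ run through the cosets of
$V_0$ and writing $g(P)$ for the sum of $g$ over $P$, we get
$$1\lesssim\sum_{y\in y_0+V_0}\nu(y)=\sum_Pg(P)g(P+y_0)\le\max_Pg(P).\qedhere$$
\end{proof}

\begin{thm}\label{inverse}
Let $0<\alpha<1$. There is a constant $C=C(A,\alpha)$ with the following property.
Let $N=q^2N_0$ with $N_0$ square free, let $K\ge1$, and let $\psi\in L^2(\Z_N)$ be
normalized with
$$h_\alpha\left(U_N(A)^k\psi\right)\le\frac12\log N+\log K\qquad\text{for all }k\in\Z .$$
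Then $N_0\le(2K)^C$. Moreover, for every $0<\varepsilon\le\frac12$ there is a linear
combination $\psi'$ of at most $(K/\varepsilon)^C$ combs with
$\|\psi-\psi'\|_2\le\varepsilon$.
\end{thm}

\begin{proof}
The first claim is Lemma~\ref{key} with $\varepsilon=\frac12$ and $\Omega=\Z_N$. For
the second we apply the lemma with $\varepsilon/2$ in place of $\varepsilon$. Let
$\Omega$ be the union of those cosets of $V_0$ whose mass is less than the lower
bound in its conclusion. Then necessarily $\mu(\Omega)<\varepsilon^2/4$, and there
are $\lesssim1$ other cosets. Each coset of $V_0$ lies in one residue class modulo
$q$. So all but $\varepsilon^2/4$ of the mass of $\psi$ lies in $\lesssim1$ residue
classes modulo $q$. The same is true of $U\psi$, which satisfies the same
hypothesis.

Decompose $\psi$ orthogonally according to the characters $\chi$ of
$V_0\times V_0$, and put $\Lambda=\{0\}\times V_0$. The joint eigenspaces of the
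$T(z)$, $z\in\Lambda$, consist of the functions supported in one residue class
modulo $q$. The statement about $\psi$ therefore says that, apart from components
of total mass at most $\varepsilon^2/4$, the restriction of $\chi$ to $\Lambda$ takes
$\lesssim1$ values. By (\ref{egorov}), the statement about $U\psi$ says the same of
the restriction of $\chi$ to $\Lambda A$. The group
$\Lambda+\Lambda A=(c\cdot V_0)\times V_0$ has index at most $|c|$ in $V_0\times V_0$.
Hence $\lesssim1$ characters carry all but $\varepsilon^2/2$ of the mass. Each of
them accounts for $N_0\lesssim1$ combs.
\end{proof}

\begin{thm}\label{main}
Let $0<\alpha<1$. There are constants $\delta>0$ and $C$, depending only on $A$ and
$\alpha$, such that for every $N=q^2N_0$ with $N_0$ square free, every normalized
eigenfunction $\psi$ of $U_N(A)$ satisfies
$$h_\alpha(\psi)\ge\frac12\log N+\delta\log N_0-C .$$
For the standard quantization there is a normalized eigenfunction with
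$h_\alpha(\psi)\le\frac12\log N+\frac12\log N_0+\log2$.
\end{thm}

\begin{proof}
An eigenfunction satisfies (\ref{hyp}) with $K=e^{h_\alpha(\psi)}/\sqrt N$. If
$K\ge1$, the lower bound follows from Theorem~\ref{inverse}. If $K<1$, that theorem
shows that $N_0$ is bounded, and it remains to bound $K$ from below. Take
$\eta=\frac14$ in (\ref{trunc}). The function $u_{1,\eta}$ has mass at least
$(1-2\eta)^2=\frac14$ on the support of $u_{0,\eta}$. By Lemma~\ref{sparse} this
gives $\frac14\le|c|M(\eta)^2/N$, so $K$ is bounded below in terms of $A$ and
$\alpha$. The upper bound follows from the remark in Section~2.
\end{proof}

\begin{cor}
Let $0<p<2$. There is a $\delta=\delta(A,p)>0$ such that every eigenfunction $\psi$
of $U_N(A)$ satisfies
$$\|\psi\|_p\gg_{A,p}N^{\frac14-\frac1{2p}}N_0^\delta\,\|\psi\|_2 .$$
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} with (\ref{lp}).
\end{proof}

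\begin{cor}
For every $\theta>0$ there is a $\delta=\delta(A,\theta)>0$ such that the following
holds for all large square free $N$. If $\psi$ is a normalized eigenfunction of
$U_N(A)$ and $S\subseteq\Z_N$ has at most $N^{1/2+\delta}$ points, then the mass of
$\psi$ outside $S$ is at least $N^{-\theta}$.
\end{cor}

\begin{proof}
Take $\alpha=1/(1+2\theta)$. If the mass outside $S$ is less than $N^{-\theta}$,
then H\"older's inequality gives
$$\sum_x\mu(x)^\alpha\le|S|^{1-\alpha}+N^{1-\alpha-\theta\alpha}
\le2N^{(1-\alpha)(1/2+\delta)}.$$
For small $\delta$ and large $N$ this contradicts Theorem~\ref{main}.
\end{proof}

\begin{remark*}
Theorem~\ref{main} has no analogue for $\alpha>1$. If $U^r$ is a scalar, then some
eigenspace has dimension at least $N/r$. This eigenspace contains a normalized
function with $\mu(x)\ge1/r$ at some point, so that
$h_\alpha\le\frac\alpha{\alpha-1}\log r$. Along the sequences of \cite{BD} this is
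$O(\log\log N)$. For $\alpha=1$ our proof breaks down at (\ref{trunc}), since a bound
for the Shannon entropy does not make the discarded mass polynomially small.
Whether the theorem holds for the Shannon entropy remains open.
\end{remark*}

\end{document}
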